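# Rigidity of the moduli stacks of stable and of smooth curves in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hacking proved that $\overline{\mathcal M}_{g,n}$ is rigid in characteristic zero. We prove that it is rigid over every field, with exactly two exceptions: $\overline{\mathcal M}_{1,1}$ and $\overline{\mathcal M}_{1,2}$ in characteristic 2. We also prove that the open stack $\mathcal M_{g,n}$ is rigid over every field when $g\ge4$. In characteristic zero its tangent bundle has no cohomology in degrees below $g-2$, and $\mathcal M_3$ is not rigid.

## 1. Introduction

Let $2g-2+n>0$ and $d=3g-3+n$, and let $B\subset\overline{\mathcal M}_{g,n}$ be the boundary. First-order deformations of a smooth Deligne–Mumford stack are classified by $H^1(T)$, where $T$ is the tangent bundle. The stack is *rigid* if this group vanishes.

### Previous results

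Confirming a prediction of Kapranov, Hacking [Ha] proved that $\overline{\mathcal M}_{g,n}$ is rigid in characteristic zero. He also showed there that $H^i(T(-\log B))=0$ for $i<d$ and $H^i(T)=0$ for $i<d-1$. Okawa and Sano [OS] proved that the second Hochschild cohomology vanishes for all but finitely many $(g,n)$, again in characteristic zero.

In characteristic $p$, Fantechi and Massarenti [FM] proved rigidity for $g=0$. For fixed $(g,n)$ with $g>0$, semicontinuity gives rigidity outside an unspecified finite set of primes. The obstacle, explained in [FM, §2], is that the cotangent line bundles are only semiample, so the Deligne–Illusie vanishing theorem does not apply. For small $p$ the stack is also not tame.

These results concern the compactified stack. Hacking points to the analogy between $\mathcal M_g$ and a ball quotient, which suggests that $\mathcal M_g$ itself should be rigid. I know of no earlier proof of this for any $g\ge 4$.

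### New results

**Theorem A.** *Let $k$ be a field of characteristic $p>0$.*

1. *$H^1(\overline{\mathcal M}_{g,n},T)=0$, unless $p=2$ and $(g,n)$ is $(1,1)$ or $(1,2)$. In these two cases it has dimension one.*
2. *$H^1(\overline{\mathcal M}_{g,n},T(-\log B))=0$ for all $(g,n)$.*
3. *$H^i(T(-\log B))=0$ for $i<\min(d,p)$, and $H^i(T)=0$ for $i<\min(d-1,p)$.*

**Theorem B.** *Let $k$ be any field. Let $U\subset\overline{\mathcal M}_{g,n}$ be an open union of strata of the stratification by dual graphs, for example $\mathcal M_{g,n}$ or the locus of curves of compact type.*

1. *If $g\ge4$, then $U$ is rigid.*
2. *In characteristic zero, $H^i(U,T)=0$ for all $i<g-2$.*
3. *In characteristic zero, $H^1(\mathcal M_3,T)$ is infinite-dimensional. So the bound in (1) cannot be lowered.*

All these stacks are defined and smooth over $\mathbb Z$. In each rigid case, induction over small extensions therefore shows that every flat deformation over an Artin local ring is isomorphic to the standard one. In particular, for perfect $k$ of characteristic $p$, the lifting to each truncated Witt ring is unique up to isomorphism.

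The main tool is a vanishing theorem. Let $\psi_i$ be the cotangent line bundle at the $i$-th marking. For $a\in\mathbb Z_{\ge0}^n$ put $\psi^{a}=\bigotimes_i\psi_i^{a_i}$.

**Theorem C.** *In characteristic $p>0$, for every $a\ne0$,*
$$H^j\big(\overline{\mathcal M}_{g,n},\Omega^i(\log B)\otimes\psi^{-a}\big)=0\qquad\text{for } i+j<\min(d,p+1).$$

To prove it, we show that the fibres of the contraction defined by $\psi^a$ are built from smaller moduli stacks whose conormal directions are again cotangent lines. Induction then controls local cohomology along these fibres. This replaces Serre vanishing in the Frobenius argument of Deligne, Illusie and Raynaud [DI], and it needs no tameness. The range includes total degree $p$, which is needed for rigidity in characteristic 2. The passage from Theorem C to Theorem A(3) is Hacking's reduction.

## 2. Conventions and standard facts

Cohomology commutes with field extension, so we take $k$ algebraically closed unless stated otherwise. On $\overline{\mathcal M}_{g,n}$ and on products of such stacks, $\Omega^i$ denotes the sheaf of $i$-forms *with logarithmic poles along the boundary*. A sheaf is *filtered by* certain sheaves if it has a finite filtration whose quotients are among them.

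We use three facts about quasi-coherent cohomology on separated Deligne–Mumford stacks of finite type over $k$. None requires tameness.

* Cohomology commutes with filtered colimits.
* The Künneth formula holds.
* If $\phi:P\to F$ is a torsor under a finite group and $H^j(P,\phi^*E)=0$ for all $j<t$, then $H^j(F,E)=0$ for all $j<t$.

The first two follow from the Čech complex of an affine étale cover. The third follows from the Hochschild–Serre spectral sequence.

Facts (F1)–(F3) below are standard and hold in every characteristic; see [DM], [Kn], [Ha, §§3–4] and [FM, §2].

**(F1) Forgetting a point.** The map $\pi:\overline{\mathcal M}_{g,n+1}\to\overline{\mathcal M}_{g,n}$ is the universal curve. Let $\Sigma_1,\dots,\Sigma_n$ be its disjoint sections and $\Sigma$ their sum. Then
$$\psi_{n+1}=\omega_\pi(\Sigma),\quad \psi_i=(\pi^*\psi_i)(\Sigma_i),\quad \psi_{n+1}|_{\Sigma_i}=\mathcal O,\quad \mathcal O(\Sigma_i)|_{\Sigma_i}=\psi_i^{-1}.$$
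If $\kappa:C'\to C$ stabilizes a family of stable curves after forgetting $x_{n+1}$, then $R\kappa_*\mathcal O=\mathcal O$ and $\kappa^*\omega_C(x_1+\dots+x_n)=\omega_{C'}(x_1+\dots+x_n)$.

**(F2) Kodaira–Spencer.** For $b\ge1$ put
$$V_b=R^1\pi_*\psi_{n+1}^{-b}.$$
This is a vector bundle whose formation commutes with base change, and $R\pi_*\psi_{n+1}^{-b}=V_b[-1]$. The class of the extension
$$0\to\pi^*\Omega^1\to\Omega^1\to\psi_{n+1}\to0$$
gives an isomorphism $T(-\log B)\cong V_1$.

**(F3) Gluing.** Let $\Gamma$ be a stable graph with $c$ edges. Write $\overline{\mathcal M}_\Gamma=\prod_v\overline{\mathcal M}_{g_v,n_v}$ and $\mathcal M_\Gamma=\prod_v\mathcal M_{g_v,n_v}$. The gluing map $\xi_\Gamma:\overline{\mathcal M}_\Gamma\to\overline{\mathcal M}_{g,n}$ is representable, finite and unramified, and $\xi_\Gamma^*\psi_i=\psi_i$. Its normal bundle is $\bigoplus_eN_e$, where $N_e=\psi_h^{-1}\otimes\psi_{h'}^{-1}$ for the edge $e=\{h,h'\}$. There is a residue sequence
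$$0\to\Omega^1_{\overline{\mathcal M}_\Gamma}\to\xi_\Gamma^*\Omega^1\to\mathcal O^{\oplus c}\to0.$$
The stack $\mathcal M_\Gamma$ is an $\operatorname{Aut}\Gamma$-torsor over the stratum of $\Gamma$. Likewise $\overline{\mathcal M}_\Gamma$ is an $\operatorname{Aut}\Gamma$-torsor over the normalization of the closure of that stratum.

**(F4) Keel's theorem** [Ke, Theorem 0.4]. Each $\psi_i$ is nef and big, and has positive degree on every complete irreducible curve not contained in $B$. In characteristic $p$ it is semiample. (The cases $(0,3)$ and $(1,1)$ are immediate.)

## 3. Two lemmas on local cohomology

**Lemma 3.1.** *Let $X$ be a smooth separated Deligne–Mumford stack of finite type, $E$ a vector bundle on $X$, and $F\subset X$ a smooth closed substack of codimension $c$ with normal bundle $N$. Let $\phi:P\to F$ be a torsor under a finite group, and let $\phi^*N$ have a filtration with successive line bundle quotients $N_1,\dots,N_c$. Suppose that*
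$$H^j(P,\phi^*E\otimes N_1^{m_1}\otimes\dots\otimes N_c^{m_c})=0$$
*for all $j<t$ and all $m_1,\dots,m_c\ge1$. Then $H^j_F(X,E)=0$ for $j<t+c$.*

*Proof.* Let $I$ be the ideal of $F$. The sheaf $\mathcal Ext^q(I^m/I^{m+1},E)$ vanishes for $q\neq c$. For $q=c$ it equals
$$E_m=E|_F\otimes\det N\otimes(\operatorname{Sym}^mN^\vee)^\vee.$$
Hence $\mathcal H^q_F(E)=\varinjlim\mathcal Ext^q(\mathcal O/I^m,E)$ vanishes for $q\ne c$, and $\mathcal H^c_F(E)$ has an exhaustive increasing filtration with quotients $E_m$.

Each $\phi^*E_m$ is filtered by the bundles in the hypothesis. So $H^j(F,E_m)=0$ for $j<t$. The lemma follows from $H^j_F(X,E)=H^{j-c}(X,\mathcal H^c_F(E))$. ∎

**Lemma 3.2.** *Let $X$ be a proper Deligne–Mumford stack, $f:X\to\mathbb P^r$ a morphism, and $E$ a coherent sheaf. Suppose that $H^j_{f^{-1}(y)}(X,E)=0$ for all closed points $y$ and all $j<t$. Then $H^j(X,E\otimes f^*\mathcal O(-l))=0$ for $j<t$ and $l\gg0$.*

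*Proof.* The complex $K=\tau_{\le t}Rf_*E$ is bounded with coherent cohomology [Ol]. In degrees $j<t$ we have
$$H^j_y(K)=H^j_{f^{-1}(y)}(X,E),\qquad \mathbb H^j(K(-l))=H^j(X,E\otimes f^*\mathcal O(-l)).$$
Put $D=R\mathcal Hom(K,\omega_{\mathbb P^r}[r])$. By local duality, $H^j_y(K)$ is the Matlis dual of $\mathcal H^{-j}(D)_y$. Thus $\mathcal H^{-j}(D)=0$ for $j<t$. For $l\gg0$, Serre duality and Serre vanishing on $\mathbb P^r$ give
$$\mathbb H^j(K(-l))^\vee=\mathbb H^{-j}(D(l))=H^0(\mathcal H^{-j}(D)(l))=0.\qquad∎$$

## 4. Proof of Theorem C

Put $X=\overline{\mathcal M}_{g,n}$, $L=\psi^a$ and $t=\min(d,p+1)$. We argue by induction on $d$. For $d=0$ there is nothing to prove.

We first record a consequence of the Künneth formula. Suppose Theorem C holds for each factor of $P=\prod_v\overline{\mathcal M}_{g_v,n_v}$, and let every $a_v$ be nonzero. Then
$$H^j\big(P,\Omega^i_P\otimes\boxtimes_v\psi^{-a_v}\big)=0\qquad\text{for }i+j<\min(\dim P,p+1).\tag{4.1}$$
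Indeed, if the factors have dimensions $d_v$, a nonzero Künneth summand has total degree at least $\sum_v\min(d_v,p+1)\ge\min(\dim P,p+1)$.

By (F4), there are $m>0$ and a morphism $f:X\to\mathbb P^r$ with $f^*\mathcal O(1)=L^m$.

### Step 1. The fibres of $f$

The decomposition used here is the one underlying the Kontsevich–Looijenga quotients of $\overline M_{g,n}$; see [Lo] and the introduction of [Ke].

Call a vertex of a stable graph *active* if it carries a marking $i$ with $a_i>0$, and *passive* otherwise. We use the same terms for components of a curve. Call $\Gamma$ *admissible* if every edge has an active end. For such $\Gamma$ put
$$A=\prod_{v\text{ active}}\mathcal M_{g_v,n_v},\qquad P=\prod_{v\text{ passive}}\overline{\mathcal M}_{g_v,n_v}.$$
For $\alpha\in A(k)$, the map $\phi=\xi_\Gamma(\alpha,-):P\to X$ is representable, finite and unramified. We call its scheme-theoretic image $F$ a *leaf*.

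Every stable curve $C$ lies on a leaf: contract all edges of its dual graph that have no active end. Conversely, if $C$ lies on the leaf of $(\Gamma,\alpha)$, then the edges of $\Gamma$ are exactly the nodes of $C$ on active components, and $\alpha$ consists of the pointed normalizations of these components. So $C$ determines $(\Gamma,\alpha)$ up to isomorphism, and the leaves partition $X(k)$.

*Each closed fibre of $f$ is, as a set, a finite disjoint union of leaves.* The bundle $\phi^*L$ is trivial and $P$ is proper and connected, so $f$ is constant on each leaf.

For finiteness, fix $\Gamma$ and $z\in P(k)$. Consider $f\circ\xi_\Gamma(-,z)$ on the product $\overline A$ of the compactified active factors. A complete irreducible curve in $\overline A$ that meets $A$ projects, in some factor, onto a curve not contained in the boundary. By (F4), $L$ has positive degree on it. So this map has finite fibres on $A$. As there are finitely many graphs, the claim follows.

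### Step 2. Each leaf is smooth, and $P\to F$ is a torsor

Let $G=\operatorname{Aut}(\Gamma,\alpha)$. An element is an automorphism of $\Gamma$ together with compatible isomorphisms between the pointed curves making up $\alpha$. This finite group acts on $P$ over $X$.

Let $C\in F(k)$, and let $S$ be the spectrum of its universal deformation ring. Since $\phi$ is finite and unramified, $P\times_XS$ is a disjoint union of closed subschemes of $S$. They are indexed by the identifications of $(\Gamma,\alpha)$ with the data determined by $C$, so $G$ permutes them simply transitively.

Each of these subschemes is the locus where the nodes on active components persist and the pointed normalizations of the active components deform trivially. This locus is formally smooth and does not depend on the identification. Scheme-theoretic image commutes with flat base change, so the locus equals $F\times_XS$. Hence $F$ is smooth and $\phi:P\to F$ is a $G$-torsor.

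### Step 3. Vanishing for large powers of $L$

Let $c=d-\dim P$. The pullback to $P$ of the normal bundle of $F$ is an extension of $\bigoplus_eN_e|_P$ by the trivial bundle $T_\alpha A\otimes\mathcal O_P$. If both ends of $e$ are active, then $N_e|_P$ is trivial. Otherwise $N_e|_P=\psi_h^{-1}$, where $h$ is the passive half of $e$.

Every passive vertex meets an edge, because $\Gamma$ is connected and has an active vertex. Therefore each product $N_1^{m_1}\otimes\dots\otimes N_c^{m_c}$ in Lemma 3.1 has the form $\boxtimes_v\psi^{-a_v}$ with every $a_v\ne0$.

By (F3), $\phi^*\Omega^i$ is filtered by the bundles $\Omega_P^{i'}$ with $i'\le i$. Also $\phi^*L$ is trivial. All passive factors have dimension less than $d$, so (4.1) applies; it is vacuous if $P$ is a point. Lemma 3.1 gives, for every integer $s$,
$$H^j_F(X,\Omega^i\otimes L^{-s})=0\qquad\text{for }i+j<c+\min(d-c,p+1).$$
This bound is at least $t$. By Step 1, the vanishing for $i+j<t$ also holds with supports in any closed fibre of $f$. Applying Lemma 3.2 for $s=0,\dots,m-1$, we obtain
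$$H^j(X,\Omega^i\otimes L^{-l})=0\qquad\text{for }i+j<t\text{ and }l\gg0.\tag{4.2}$$

### Step 4. Global sections

We show directly that, for every nonzero $b\in\mathbb Z_{\ge0}^n$,
$$H^0(X,\Omega^i\otimes\psi^{-b})=0\qquad\text{for }1\le i<d.\tag{4.3}$$
We may assume $b_n>0$. Since $d\ge2$, the forgetful map $X\to\overline{\mathcal M}_{g,n-1}$ exists. Let $C$ be a smooth fibre, let $K=\omega_C(x_1+\dots+x_{n-1})$, and let $Q$ be the cotangent space of the base at this point. Thus $\dim Q=d-1$.

We have $\psi^b|_C=K^{b_n}(\sum_{l<n}b_lx_l)$, and $K$ has a nonzero section. So $\psi^{-b}|_C$ embeds in $K^{-1}$. It suffices to prove $H^0(C,\Omega^i|_C\otimes K^{-1})=0$.

By (F2) there is an exact sequence
$$0\to\Lambda^iQ\otimes K^{-1}\to\Omega^i|_C\otimes K^{-1}\to\Lambda^{i-1}Q\otimes\mathcal O_C\to0.$$
The left term has no sections. Identify $H^1(K^{-1})$ with $Q^\vee$ by Kodaira–Spencer, and choose a basis $q_s$ of $Q$. The connecting map is
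$$\beta\longmapsto\pm\sum_s(q_s\wedge\beta)\otimes q_s^\vee.$$
It is injective because $i-1<\dim Q$. This proves (4.3).

### Step 5. Frobenius descent

All the groups in question are defined over $\mathbb F_p$, and in this step we work over that field. Let $\mathrm{Fr}$ be the Frobenius of $X$. The pair $(X,B)$ lifts to $\mathbb Z/p^2$, so the logarithmic Deligne–Illusie theorem [DI, 2.1 and §4.2] gives
$$\tau_{<p}\mathrm{Fr}_*\Omega^\bullet\cong\bigoplus_{i<p}\Omega^i[-i]\tag{4.4}$$
in the derived category of $\mathcal O_X$-modules on the étale site.

The proof applies to Deligne–Mumford stacks (compare [Sa, §1.1] and [OS, §3]). We recall why tameness plays no role. Choose an étale cover of the lifting by charts with coordinates adapted to $B$, and lift Frobenius by raising the coordinates to the $p$-th power. These lifts extend uniquely along étale maps. The maps $\widetilde{\mathrm{Fr}}{}^*/p$ on logarithmic 1-forms, together with the homotopies $(\widetilde{\mathrm{Fr}}{}_2^*-\widetilde{\mathrm{Fr}}{}_1^*)/p$ on double overlaps, define a map from $\Omega^1[-1]$ to the Čech resolution of $\mathrm{Fr}_*\Omega^\bullet$. Products and antisymmetrization give the maps for $i<p$. That they yield (4.4) is the Cartier isomorphism, which is a local statement.

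Let $M$ be a positive power of $L$, and suppose $H^j(\Omega^i\otimes M^{-p})=0$ for all $i+j<t$. We prove the same for $M^{-1}$.

Fix $s<t$, so $s\le p$. The projection formula and the Hodge spectral sequence give $\mathbb H^s(\mathrm{Fr}_*\Omega^\bullet\otimes M^{-1})=0$. Since $s-1<p$, we also have $\mathbb H^{s-1}(\tau_{\ge p}\mathrm{Fr}_*\Omega^\bullet\otimes M^{-1})=0$. Thus (4.4) yields an injection
$$\bigoplus_{i<p}H^{s-i}(\Omega^i\otimes M^{-1})\hookrightarrow\mathbb H^s(\mathrm{Fr}_*\Omega^\bullet\otimes M^{-1})=0.$$
The only remaining case is $(i,j)=(p,0)$ with $p<d$, and it is covered by (4.3).

By (4.2), the required vanishing holds for $L^{-p^e}$ when $e\gg0$. Descending induction on $e$ proves Theorem C. ∎

## 5. Proof of Theorem A

### The general case

By (F2),
$$H^i(\overline{\mathcal M}_{g,n},T(-\log B))=H^{i+1}(\overline{\mathcal M}_{g,n+1},\psi_{n+1}^{-1}).$$
By Theorem C this vanishes for $i<\min(d,p)$.

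Let $\nu:B^\nu\to B$ be the normalization and $\mathcal N$ its normal bundle. There is an exact sequence
$$0\to T(-\log B)\to T\to\nu_*\mathcal N\to0.\tag{5.1}$$
Each component of $B^\nu$ is $[\overline{\mathcal M}_\Gamma/\operatorname{Aut}\Gamma]$ for a graph with one edge $e$, and $\mathcal N$ pulls back to $N_e$. By (4.1), $H^i(B^\nu,\mathcal N)=0$ for $i<\min(d-1,p+1)$.

This proves (3). Since $p\ge2$, it also proves (1) for $d\ge3$ and (2) for $d\ge2$.

The case $(0,3)$ is trivial. For $(0,4)$, the two bundles are $\mathcal O(2)$ and $\mathcal O(-1)$ on $\mathbb P^1$. For $(0,5)$, the bundle $\mathcal N$ is $\mathcal O_{\mathbb P^1}(-1)$ on each component, so (5.1) gives $H^1(T)=0$. It remains to treat $(1,1)$ and $(1,2)$.

### Line bundles on $\overline{\mathcal M}_{1,1}$

Put $M=\overline{\mathcal M}_{1,1}$ and $\lambda=\psi_1$. The universal curve has $\omega_\pi=\pi^*\lambda$ and $R^1\pi_*\mathcal O=\lambda^{-1}$. The discriminant $\Delta\in H^0(\lambda^{12})$ cuts out $B$, which is the classifying stack of $\mathbb Z/2$. Hence
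$$T_M(-\log B)=V_1=\lambda^{-2},\qquad T_M=\lambda^{10}.$$
The cohomology of powers of $\lambda$ is familiar from topological modular forms (compare [Ba]). We prove directly what we need.

**Lemma 5.1.** *In every characteristic, $H^1(M,\lambda^{-1})=H^1(M,\lambda^{-2})=0$.*

*Proof.* We use the standard notation for Weierstrass equations [De]. Let $R=k[a_1,a_2,a_3,a_4,a_6]$ with $\deg a_i=i$. Let $G$ be the group of substitutions $x\mapsto x+r$, $y\mapsto y+sx+t$, where $r,s,t$ have degrees $2,1,3$. Then $M$ is the open substack of
$$\mathcal W=[\operatorname{Spec}R/(G\rtimes\mathbb G_m)]$$
obtained by removing the locus $Z$ of cuspidal cubics.

The groups $H^*(\mathcal W,\lambda^w)$ are computed by the degree $w$ part of the complex $R\otimes k[G]^{\otimes\bullet}$. So they vanish for $w<0$. For such $w$, the local cohomology sequence identifies $H^1(M,\lambda^w)$ with the degree $w$ part of $H^2_Z(R)^G$.

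The reduced scheme $Z$ is the $G$-orbit of the origin $y^2=x^3$. It is smooth of codimension two. Its ideal is $(a_1,a_3)$ in characteristic 2, $(b_2,b_4)$ in characteristic 3, and $(c_4,c_6)$ otherwise.

As in Lemma 3.1, $H^2_Z(R)$ has an exhaustive filtration whose quotients are the sections of the equivariant bundles $\det N\otimes(\operatorname{Sym}^mN^\vee)^\vee$ on $Z$. A $G$-invariant section is determined by its value at the origin. The fibres at the origin lie in degrees at most $-4$. So there are no invariants of degree $-1$ or $-2$. ∎

### The case $(1,1)$

Lemma 5.1 proves (2). By (5.1), it also shows that $H^1(T_M)$ injects into $H^1(B,T_M|_B)=H^1(\mathbb Z/2,k)$. This group is zero for $p\ne2$ and one-dimensional for $p=2$.

Let $p=2$. Filtering by pole order gives an extension
$$0\to\lambda^{-2}\to\pi_*\big(\mathcal O(3\Sigma)/\mathcal O(\Sigma)\big)\to\lambda^{-3}\to0,$$
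with class $\eta\in H^1(M,\lambda)$. At the nodal cubic $y^2+xy=x^3$, the middle term has basis $x,y$, and the involution acts by $y\mapsto y+x$. Hence $\eta|_B\ne0$.

The Hasse invariant $a_1\in H^0(M,\lambda)$ does not vanish on $B$. Therefore $a_1^9\eta$ is a nonzero element of $H^1(M,\lambda^{10})$, and $\dim H^1(T_M)=1$.

### The case $(1,2)$

Let $\pi:X=\overline{\mathcal M}_{1,2}\to M$, and let $I$ be the ideal of the node of the singular fibre. Near the node, $\pi$ has the form $(u,v)\mapsto uv$. So there is an exact sequence
$$0\to\pi^*\lambda^{-1}\to T_X\to I\otimes\pi^*T_M\to0.$$
We have $\pi_*I=\mathcal O(-B)$ and $R^1\pi_*I=\lambda^{-1}$. Pushing forward gives
$$0\to\lambda^{-1}\to\pi_*T_X\to\lambda^{-2}\xrightarrow{\ \delta\ }\lambda^{-2}\to R^1\pi_*T_X\to\lambda^9\to0.$$
Over $\mathcal M_{1,1}$, the map $\delta$ is the Kodaira–Spencer isomorphism. It is therefore a nonzero scalar. Thus $\pi_*T_X=\lambda^{-1}$ and $R^1\pi_*T_X=\lambda^9$.

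The map from $T_X$ to the normal bundle $\lambda^{-1}$ of the section $\Sigma$ gives a retraction of $\pi_*T_X\to R\pi_*T_X$. Hence $R\pi_*T_X\cong\lambda^{-1}\oplus\lambda^9[-1]$. By Lemma 5.1,
$$H^1(X,T_X)\cong H^0(M,\lambda^9).$$
For $p\ne2$ this is zero, since the elliptic involution acts by $-1$. For $p=2$ it contains $a_1^9\neq0$. It has dimension at most one, because a section vanishing on $B$ comes from $H^0(\lambda^{-3})=0$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

We work with a class of bundles that is preserved, up to filtrations, by restriction to strata and by forgetting points.

A *monomial of length $r\geq0$* on $\overline{\mathcal M}_{g,n}$ is a bundle written in the form
$$W=V_{b_1}\otimes\dots\otimes V_{b_r}\otimes\psi^{-a},\qquad b_i\ge1,\quad a\in\mathbb Z^n_{\ge0}.$$
It is *pointed* if $a\ne0$. It is *nontrivial* if it is pointed or $r>0$.

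**Lemma 6.1.** *If $\Gamma$ has $c$ edges, there is an exact sequence*
$$0\to\mathcal O^{\oplus c}\to\xi_\Gamma^*V_b\to\bigoplus_v\mathrm{pr}_v^*V_b\to0.\tag{6.1}$$
*On $\overline{\mathcal M}_{g,n+1}$ there is an exact sequence*
$$0\to Q_b\to V_b\to\pi^*V_b\to0,\tag{6.2}$$
*where $Q_b$ is filtered by $\psi_{n+1}^{-1},\dots,\psi_{n+1}^{-b}$.*

*Proof.* Let $K$ be the relative dualizing sheaf of the universal curve, twisted by all the markings.

For (6.1), tensor the normalization sequence at the $c$ nodes with $K^{-b}$ and push forward. The residue trivializes $K$ at each node, and $K^{-b}$ has no sections on any component of a fibre.

For (6.2), let $x$ be the last marking. By (F1), the derived pushforward of $K^{-b}(bx)$ is $\pi^*V_b[-1]$. Push forward the sequence
$$0\to K^{-b}\to K^{-b}(bx)\to K^{-b}(bx)/K^{-b}\to0.$$
Its last term is filtered by $K^{-b}(mx)|_x=\psi_{n+1}^{-m}$ for $1\le m\le b$. ∎

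### Vanishing on the compactification

**Proposition 6.2.** *Let $W$ be a nontrivial monomial of length $r$. Then $H^j(\overline{\mathcal M}_{g,n},W)=0$*

* *for $j<d$, in characteristic zero;*
* *for $j+r<\min(d,p+1)$, in characteristic $p$.*

*Proof in characteristic zero.* We use the vanishing theorem in the appendix of [Ha]. It says that a nef and big line bundle $L$ on a smooth proper Deligne–Mumford stack with projective coarse space satisfies $H^j(L^{-1})=0$ for $j$ below the dimension. Together with (F4), this settles $r=0$.

For $r>0$, let $Y$ be the $r$-fold fibre power of the universal curve over $X=\overline{\mathcal M}_{g,n}$. Let $K_s$ be the pullback of $\psi_{n+1}$ from the $s$-th factor, and put $L=\psi^a\otimes\bigotimes_sK_s^{b_s}$. The relative Künneth formula gives
$$H^j(X,W)=H^{j+r}(Y,L^{-1}).$$
The bundle $L$ is nef. It is big because
$$L^{d+r}\ge K_1^{d+1}K_2\cdots K_r=(2g-2+n)^{r-1}\,\psi_{n+1}^{d+1}>0.$$
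The birational map $\rho:\overline{\mathcal M}_{g,n+r}\to Y$ is a composite of flat base changes of stabilization maps. So $R\rho_*\mathcal O=\mathcal O$ by (F1). Now apply the vanishing theorem to $\rho^*L$ on $\overline{\mathcal M}_{g,n+r}$, which has dimension $d+r$.

*Proof in characteristic $p$.* We use induction on $r$, for all $n$ simultaneously. The case $r=0$ is Theorem C.

Write $W=V\otimes V_b\otimes\psi^{-a}$, where $V$ is a product of $r-1$ bundles $V_{b_i}$. Put $a'=(a,b)$ and $E=\pi^*V\otimes\psi^{-a'}$. By (F1) and (F2),
$$H^j(W)=H^{j+1}\Big(\overline{\mathcal M}_{g,n+1},\,E\big(\textstyle\sum_ia_i\Sigma_i\big)\Big).$$
The quotient $E(\sum a_i\Sigma_i)/E$ is filtered by the following bundles on $\Sigma_i\cong\overline{\mathcal M}_{g,n}$:
$$V\otimes\psi_i^{-m}\otimes\bigotimes_{l\ne i}\psi_l^{-a_l},\qquad1\le m\le a_i.$$
These are pointed monomials of length $r-1$, so their $H^{j+1}$ vanishes by induction.

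It remains to show $H^{j+1}(E)=0$. Tensoring the resolutions (6.2) gives a left resolution of $E$. Its term in degree $-s$ is filtered by pointed monomials of length $r-1-s$ on $\overline{\mathcal M}_{g,n+1}$. By induction, that term has no cohomology in degree $j+1+s$. Hence $H^{j+1}(E)=0$. ∎

### Vanishing on the open stack

Put $\ell=\infty$ in characteristic zero and $\ell=2$ in positive characteristic.

**Proposition 6.3.** *Let $W$ be a monomial of length $r$, and let $j+r\le\ell$. Then $H^j(\mathcal M_{g,n},W)=0$ in each of the following cases:*

*(a) $W$ is nontrivial and $j<g-2$;*

*(b) $W$ is pointed and $j<g-1$.*

We prove this by induction on $d$, using the next lemma.

**Lemma 6.4.** *Assume Proposition 6.3(b) in all dimensions less than $d$. Let $Z\subset B$ be a closed union of strata. Let $W$ be a monomial of length $r$, or let $W=T$ and $r=1$. Then*
$$H^j_Z(\overline{\mathcal M}_{g,n},W)=0\qquad\text{for }j<t:=\min(g-1,\ell+2-r).$$

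*Proof.* By the long exact sequences of local cohomology, it suffices to treat one stratum, inside an open substack in which it is closed. Let its graph $\Gamma$ have $c\ge1$ edges. By Lemma 3.1, it is enough to show
$$H^j\Big(\mathcal M_\Gamma,\ \xi_\Gamma^*W\otimes\bigotimes_eN_e^{m_e}\Big)=0\qquad\text{for }j<t-c\text{ and all }m_e\ge1.$$

This bundle is filtered by external products $\boxtimes_vW_v$ of monomials of length at most $r$. For a monomial $W$, this follows from (6.1). For $W=T$, it follows because $\xi_\Gamma^*T$ is, on $\mathcal M_\Gamma$, an extension of $\bigoplus_eN_e$ by $\bigoplus_v\mathrm{pr}_v^*V_1$. Every $W_v$ is pointed, since every vertex meets an edge.

Consider a Künneth summand $\bigotimes_vH^{j_v}(\mathcal M_{g_v,n_v},W_v)$ with $\sum_v j_v=j<t-c$. For every $v$ we have $j_v+r\le\ell$. The genus formula gives
$$\sum_v(g_v-1)=g-1-c>j.$$
So $j_v<g_v-1$ for some $v$. That factor vanishes by Proposition 6.3(b). ∎

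*Proof of Proposition 6.3.* Both parts are vacuous for $g\le1$. Assume both hold in dimensions less than $d$.

(a) We may assume $g\ge3$, so $d\ge6$. Consider the exact sequence
$$H^j(\overline{\mathcal M}_{g,n},W)\to H^j(\mathcal M_{g,n},W)\to H^{j+1}_B(\overline{\mathcal M}_{g,n},W).$$
The right group vanishes by Lemma 6.4. The left group vanishes by Proposition 6.2: we have $j<d$, and in characteristic $p$ we have $j+r\le2<\min(d,p+1)$.

(b) We may assume $g\ge2$ and $a_n>0$. Let $\pi:\mathcal C\to\mathcal M_{g,n-1}$ be the universal curve, so that $\mathcal M_{g,n}=\mathcal C\setminus\Sigma$. By (F1) and (6.2), the restriction of $W$ to $\mathcal M_{g,n}$ is filtered by restrictions of bundles
$$E=\pi^*W'\otimes\psi_n^{-b}$$
on $\mathcal C$, where $b\ge1$ and $W'$ is a monomial of length at most $r$. We have
$$H^j(\mathcal M_{g,n},E)=\varinjlim_mH^j(\mathcal C,E(m\Sigma)).$$

For $m=0$,
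$$H^j(\mathcal C,E)=H^{j-1}(\mathcal M_{g,n-1},W'\otimes V_b).$$
This vanishes by (a) in dimension $d-1$, since $j-1<g-2$ and $(j-1)+(r+1)\le\ell$.

For $m\ge1$, the quotient $E(m\Sigma)/E((m-1)\Sigma)$ is the direct sum of the pointed monomials $W'\otimes\psi_i^{-m}$ on the sections $\Sigma_i\cong\mathcal M_{g,n-1}$. Their $H^j$ vanishes by (b) in dimension $d-1$. So every term of the colimit is zero. ∎

### Parts (1) and (2)

We may assume $U\ne\emptyset$, so its complement $Z$ lies in $B$. Let $i<\min(g-2,\ell)$, and consider
$$H^i(\overline{\mathcal M}_{g,n},T)\to H^i(U,T)\to H^{i+1}_Z(\overline{\mathcal M}_{g,n},T).$$
The left group vanishes by Theorem A(3) in characteristic $p$, and by Hacking's theorem in characteristic zero. The right group vanishes by Lemma 6.4. Hence $H^i(U,T)=0$. This gives (2), and for $g\ge4$ it includes $i=1$ in every characteristic.

### Part (3)

Let $k$ have characteristic zero. The hyperelliptic divisor $\mathcal H\subset\mathcal M_3$ and its complement both have affine coarse spaces. These are the quotients of the spaces of smooth binary octics and of smooth plane quartics.

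Let $u$ be the inclusion of the complement, which is an affine morphism. For a quasi-coherent sheaf $E$, the sheaf $u_*u^*E$ has no higher cohomology. Neither do the kernel and cokernel of $E\to u_*u^*E$, since they are supported on $\mathcal H$. It follows that
$$H^2(\mathcal M_3,E)=0.\tag{6.3}$$

The boundary of $M_3$ in its Satake compactification has codimension two, and the Hodge class $\lambda$ is ample on that compactification. General complete intersections therefore give complete integral curves in $M_3$ of arbitrarily large $\lambda$-degree, whose general points have no automorphisms. Let $\nu:\mathcal S\to\mathcal M_3$ be the normalization of the reduced preimage of such a curve.

The cokernel of $T\to\nu_*\nu^*T$ has finite support. Together with (6.3), this shows that
$$H^1(\mathcal M_3,T)\to H^1(\mathcal S,\nu^*T)$$
is surjective.

The canonical class of $\mathcal M_3$ is $13\lambda$. So the pushforward of $\nu^*T$ to the coarse curve of $\mathcal S$ has rank 6 and degree at most $-13\deg\nu^*\lambda$. By Riemann–Roch,
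$$\dim H^1(\mathcal S,\nu^*T)\ge13\deg\nu^*\lambda-6.$$
The right side is unbounded. This completes the proof of Theorem B. ∎

## References

[Ba] T. Bauer, *Computation of the homotopy of the spectrum tmf*, Geom. Topol. Monogr. 13 (2008), 11–40.

[De] P. Deligne, *Courbes elliptiques: formulaire (d'après J. Tate)*, in Modular Functions of One Variable IV, Lecture Notes in Math. 476 (1975), 53–73.

[DI] P. Deligne and L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987), 247–270.

[DM] P. Deligne and D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969), 75–109.

[FM] B. Fantechi and A. Massarenti, *On the rigidity of moduli of curves in arbitrary characteristic*, Int. Math. Res. Not. 2017, no. 8, 2431–2463. Section numbers refer to arXiv:1407.2284.

[Ha] P. Hacking, *The moduli space of curves is rigid*, Algebra Number Theory 2 (2008), 809–818.

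[Ke] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999), 253–286.

[Kn] F. Knudsen, *The projectivity of the moduli space of stable curves, II and III*, Math. Scand. 52 (1983), 161–212.

[Lo] E. Looijenga, *Cellular decompositions of compactified moduli spaces of pointed curves*, in The Moduli Space of Curves, Progr. Math. 129 (1995), 369–400.

[Ol] M. Olsson, *On proper coverings of Artin stacks*, Adv. Math. 198 (2005), 93–106.

[OS] S. Okawa and T. Sano, *Noncommutative rigidity of the moduli stack of stable pointed curves*, arXiv:1412.7060.

[Sa] M. Satriano, *de Rham theory for tame stacks and schemes with linearly reductive singularities*, Ann. Inst. Fourier 62 (2012); arXiv:0911.2056.
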